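\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\A{\mathcal{A}}
\def\En{\mathcal{E}}
\def\NN{\mathcal{N}}
\def\dd{\mathrm{d}}
\def\ii{\mathrm{i}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}
\title{Large deviations of the current and of a tagged particle in Dyson's Brownian motion with equilibrium and lattice initial conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For Dyson's Brownian motion at unit density and any inverse temperature $\beta>0$, we study the probability that the current, or the position of a tagged particle, is of order $t$ at a large time $t$. We show that it decays at speed $t^2$ and express the rate functions through complete elliptic integrals, both for the gas in equilibrium and for the gas started from a lattice. The proof combines estimates that are uniform in the number of particles with two solutions of genus one of the complex Burgers equation. In equilibrium the rate function of the tagged particle has a third order transition at the velocity $\sqrt2\,\pi$, beyond which it is exactly quadratic.
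\end{abstract}

\section{Introduction and results}

\subsection{The Dyson gas and a tagged particle}

Dyson's Brownian motion \cite{Dyson}, or the Dyson gas, is a system of Brownian particles on a line which repel each other through a logarithmic potential. We take the gas at unit density and with period $N$. The positions $X_i$, $i\in\Z$, satisfy $X_i\le X_{i+1}$, $X_{i+N}=X_i+N$ and
\begin{equation}\label{sde}
\dd X_i=\sqrt{2/\beta}\,\dd B_i+U_i(X)\,\dd t,
\end{equation}
where $B_1,\dots,B_N$ are independent standard Brownian motions, $B_{i+N}=B_i$, and
\begin{equation}
U_i(X)=\lim_{n\to\infty}\sum_{0<|l-i|\le n}\frac1{X_i-X_l}
=\sum_{l=i+1}^{i+N-1}\frac\pi N\cot\frac{\pi(X_i-X_l)}N .
\end{equation}
For every $\beta>0$ there is a unique ordered strong solution, and each cotangent is locally integrable in time \cite{CL}. When $\beta<1$ the particles touch but keep their order.

We consider two initial conditions. In the \emph{lattice} (or quenched) case, $X_i(0)=i$. In the \emph{equilibrium} (or annealed) case, the angles $\theta_i=2\pi X_i(0)/N$ form the circular $\beta$-ensemble, with density proportional to $\prod_{i<l}|e^{\ii\theta_i}-e^{\ii\theta_l}|^\beta$. The configuration is then stationary, and we let it run over all real times. In both cases the labels are chosen so that $X_0(0)\le0<X_1(0)$, and $X_0$ is called the tagged particle, or tracer. Unless stated otherwise, limits are taken in the regime
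\begin{equation}\label{regime}
t\to\infty,\qquad N/t\to\infty,
\end{equation}
with no upper restriction on $N$.

The repulsion makes the tracer very slow. For the infinite system in equilibrium at $\beta=2$, Spohn \cite{Spohn} found that its variance grows like $\pi^{-2}\log t$. The central limit theorem on this scale, for the tracer and for the current, was proved recently by Osada and Suzuki \cite{OS}.

\subsection{Large deviations for the Dyson gas}

When $t$ is comparable to the number of particles, a large deviation moves the whole gas. This regime is described by the action of Matytsin \cite{Matytsin}, and its theory was developed by Cabanal-Duvillard, Guionnet and Zeitouni \cite{CDG,GZ,Guionnet}. Those results have speed $N^2$, so they do not resolve the events of probability $e^{-ct^2}$ which occur in the regime \eqref{regime}. For the infinite gas at a single time, Holcomb and Valk\'o \cite{HV} obtained the large deviations of the number of particles in a long interval.

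The dynamical problem for $1\ll t\ll N$ was taken up by Dandekar, Krapivsky and Mallick \cite{DKM}, with a weak trap in place of periodicity. They wrote the equations of the macroscopic fluctuation theory for the current $Q$ through the origin, in equilibrium, and solved them with the help of an expansion in the conjugate parameter $\lambda$. This led to the prediction
\begin{equation}\label{DKMformula}
\frac1{\beta t^2}\log\EE\,e^{\lambda\beta tQ}\approx\frac{\lambda^2}{\pi^2}\Big(\log\frac{\pi^3}{|\lambda|}+\frac12\Big).
\end{equation}
The right hand side is not convex, so it cannot be the exact answer for all $\lambda$. The quenched case was not treated in \cite{DKM}. To our knowledge the exact rate function was not known in either case, and no large deviation principle had been proved for any value of $\beta$.

In this article we solve both problems, for all $\beta>0$, for the current and for the tracer.

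\subsection{Current and height variables}

The height function and the current are defined by
\begin{equation}
H(x,t)=\max\{i:X_i(t)\le x\},\qquad Q(x,t)=H(0,0)-H(x,t).
\end{equation}
Thus $Q(x,t)$ is the net number of particles which pass from $(-\infty,0]$ at time $0$ to $(x,\infty)$ at time $t$. It does not depend on the labelling, and $Q(0,t)$ is the integrated current through the origin. Since the order is preserved,
\begin{equation}\label{XQ}
\{X_0(t)>x\}=\{Q(x,t)\ge1\}.
\end{equation}
We shall therefore determine the rate for $Q(\xi t,t)\approx jt$ as a function of both $\xi$ and $j$, and then set $j=0$ to reach the tracer. This route was used for the exclusion process in \cite{SV,IMS}. The typical value of $j$ is $-\xi$. By reflection, $Q(x,t)$ and $-Q(-x,t)$ have the same law up to a bounded error, so it is enough to consider $j>-\xi$.

\subsection{Exact expressions of the rate functions}

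\subsubsection{Equilibrium initial condition}

Call a pair of real numbers $(b,d)$ \emph{admissible} if $d>0$ and $2bd<\pi^2$. For such a pair set
\begin{equation}
\sigma=\sqrt{\pi^2-2bd},\qquad R(f)=(f-d)^2+\sigma^2,
\end{equation}
and define two real complete elliptic integrals, with principal square roots,
\begin{align}
j(b,d)&=\frac{\sigma^2}{2\pi}\int_{-1}^1\frac{(d-b+\ii\sigma v)\sqrt{1-v^2}}{\sqrt{(d+\ii\sigma v)^2+\pi^2}}\,\dd v,\label{jdef}\\
\lambda(b,d)&=\frac14\int_\R\Big[(f-b)\sqrt{\frac{R(f)}{f^2+\pi^2}}-(f-b-d)\Big]\dd f.\label{ldef}
\end{align}
Let $\xi_c=\sqrt2\,\pi$.

\begin{theorem}\label{thm:eq}
For the equilibrium initial condition and all $\beta>0$, $\xi\in\R$ and $j>-\xi$,
\begin{equation}
\lim\frac1{\beta t^2}\log\PP[Q(\xi t,t)\ge jt]=-\Phi(\xi,j).
\end{equation}
If $j=0$ and $\xi\ge\xi_c$, then $\Phi(\xi,0)=\pi^2\xi^2/16-\pi^4/128$. In all other cases there is a unique admissible pair with $b+d=\xi$ and $j(b,d)=j$, and
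\begin{equation}\label{Phi}
\Phi(\xi,j)=\frac{j\,\lambda(b,d)}2+\frac{\pi^2\xi^2}{16}-\frac{\pi^4}{128}
+\frac{\sigma^2}{128}\big[\sigma^2-4(b-d)(2b+d)\big].
\end{equation}
Moreover $\partial_j\Phi=\lambda(b,d)$.
\end{theorem}

\noindent{\it Remark.} For the current through the origin we have $b=-d$, and \eqref{Phi} becomes
\[
\Phi(0,j)=\frac{j\lambda}2-\frac{d^2(\pi^2+3d^2)}{32},\qquad 0<d<\infty.
\]
From \eqref{derivs} below, $j\sim2\pi^{-2}\lambda\log(1/\lambda)$ as $d\to0$. Hence \eqref{DKMformula} gives the leading logarithm of the Legendre transform of $\Phi(0,\cdot)$ at small $\lambda$.

\subsubsection{Lattice initial condition}

Let $K$ and $E$ be the complete elliptic integrals of modulus $k\in(0,1)$, and let $k'=\sqrt{1-k^2}$, $K'=K(k')$. Define
\begin{equation}\label{latpar}
\lambda(k)=4\sqrt{K^3E\,(K-E)(E-k'^2K)},\qquad
\Delta(k)=\int_0^k\frac{K'}{\pi K}\,\dd\lambda .
\end{equation}

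\begin{theorem}\label{thm:lat}
Both functions in \eqref{latpar} increase from $0$ to $\infty$. For the lattice initial condition and all $\beta>0$, $\xi\in\R$ and $j>-\xi$,
\begin{equation}
\lim\frac1{\beta t^2}\log\PP[Q(\xi t,t)\ge jt]=-\Psi(j+\xi),
\qquad\text{where}\quad\Psi(\Delta(k))=\int_0^k\lambda\,\dd\Delta .
\end{equation}
\end{theorem}

\noindent{\it Remark.} In both theorems the rate is continuous and strictly increasing in $j$, and it tends to $0$ as $j\downarrow-\xi$. Together with reflection, this gives the full large deviation principle for $Q(\xi t,t)/t$. Since $N$ may grow arbitrarily fast, a diagonal argument extends the theorems to every limit point of the law of $Q(\xi t,t)$ as $N\to\infty$ at fixed $t$. We do not discuss the identification of such limits with solutions of the infinite dimensional equation studied in \cite{Tsai}.

\subsubsection{Reduction to a variational problem}

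By a \emph{path} we mean a continuous function $h(x,s)$ in $W^{1,1}_{\rm loc}(\R^2)$ with $\partial_xh\ge-1$. In the lattice case we also require $h=0$ for $s\le0$. A path stands for a possible shape of $t^{-1}H(xt,st)-x$. Its action is Matytsin's functional, normalized at unit density,
\begin{equation}\label{action}
\A(h)=\frac14\iint L(1+\partial_xh,-\partial_sh)\,\dd x\,\dd s,\qquad
L(\rho,w)=\frac{w^2}\rho+\frac{\pi^2}3(\rho^3-3\rho+2).
\end{equation}
At $\rho=0$ the term $w^2/\rho$ is $0$ if $w=0$ and $\infty$ otherwise. The function $L$ is convex and nonnegative, and vanishes only at $(1,0)$. We also write
\[
\Delta[h]=h(0,0)-h(\xi,1).
\]
The theorems rest on three propositions, each valid for both initial conditions.

\begin{proposition}\label{prop:lower}
Let $h$ be smooth with compact support, contained in $\{s>0\}$ in the lattice case. Assume $\min\partial_xh>-1$ and $\Delta[h]>j+\xi$. Then
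\[
\liminf\frac1{\beta t^2}\log\PP[Q(\xi t,t)\ge jt]\ge-\A(h).
\]
\end{proposition}

\begin{proposition}\label{prop:upper}
Suppose that $(\beta t^2)^{-1}\log\PP[Q(\xi t,t)\ge jt]\to-I>-\infty$ along a sequence satisfying \eqref{regime}. Then there are random paths $h_y$, $y>0$, with $\EE\A(h_y)\le I$, and random functions $g_0,g_1$, such that almost surely:
\begin{itemize}
\item[(a)] $x+g_n(x)$ is nondecreasing for $n=0,1$, and $g_0(0+)-g_1(\xi-)\ge j+\xi$;
\item[(b)] $h_y(\cdot,n)\to g_n$ almost everywhere and locally boundedly as $y\to0$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{prop:opt}
Fix $\xi$. To each admissible $(b,d)$ with $b+d=\xi$ in the equilibrium case, and to each $k\in(0,1)$ in the lattice case, corresponds a path $h^*$ with the following properties.
\begin{itemize}
\item[(a)] $h^*=O(r^{-1})$ and $\nabla h^*=O(r^{-2})$ as $r=|(x,s)|\to\infty$.
\item[(b)] For every path $h$,
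\begin{equation}\label{calib}
\A(h)-\A(h^*)\ge\frac12\int(h-h^*)(x,0)\,\nu_0(x)\,\dd x-\frac12\int(h-h^*)(x,1)\,\nu_1(x)\,\dd x .
\end{equation}
Here $\nu_0,\nu_1\ge0$ have integral $2\lambda$, with $\lambda$ given by \eqref{ldef} or \eqref{latpar}. Their supports are intervals $[0,a]$ and $[\xi-a,\xi]$, and $x+h^*(x,n)$ is constant on the support of $\nu_n$. In the lattice case $\nu_0$ is absent.
\item[(c)] In the equilibrium case $\Delta[h^*]=j(b,d)+\xi$ and $\A(h^*)$ is the right hand side of \eqref{Phi}. In the lattice case $\Delta[h^*]=\Delta(k)$ and $\A(h^*)=\Psi(\Delta(k))$.
\end{itemize}
The parametrizations are one to one and have the ranges stated in the theorems. The functions $\Phi(\xi,\cdot)$ and $\Psi$ are continuous and have derivative $\lambda$ on these ranges.
\end{proposition}

These propositions are proved in Sections \ref{sec:lower}, \ref{sec:upper} and \ref{sec:opt}, respectively.

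\medskip
\noindent{\it Proof of Theorems \ref{thm:eq} and \ref{thm:lat}.}
Take one of the paths $h^*$ and let $j^*=\Delta[h^*]-\xi$. Apply Proposition \ref{prop:upper} with $j=j^*$ and insert $h_y$ in \eqref{calib}. By monotonicity,
\[
g_0-h^*(\cdot,0)\ge g_0(0+)-h^*(0,0)\ \text{ on }[0,a],\qquad
g_1-h^*(\cdot,1)\le g_1(\xi-)-h^*(\xi,1)\ \text{ on }[\xi-a,\xi],
\]
almost everywhere. (In the lattice case $g_0=h^*(\cdot,0)=0$.) Hence $\liminf_{y\to0}\A(h_y)\ge\A(h^*)$, and Fatou's lemma gives $I\ge\A(h^*)$. This is the upper bound at $j^*$.

Next multiply $h^*$ by a smooth cutoff at a large radius $r$. By (a) this changes the action by $O(r^{-2})$. Then shift slightly forward in time, mollify, and multiply by $1-\varepsilon$. By convexity these operations do not increase the action, and by continuity they change $\Delta[h^*]$ arbitrarily little. Proposition \ref{prop:lower} thus gives the lower bound $-\A(h^*)$ for every $j<j^*$. The probabilities are monotone in $j$, the values $j^*$ are dense in $(-\xi,\infty)$ and the rates are continuous, so the theorems follow. \qed

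\subsection{The tracer and a dynamical phase transition}

\begin{corollary}\label{cor}
For all $\beta>0$ and $\xi>0$,
\[
\lim\frac1{\beta t^2}\log\PP[X_0(t)>\xi t]=-\phi(\xi),
\]
where $\phi(\xi)=\Psi(\xi)$ in the lattice case and $\phi(\xi)=\Phi(\xi,0)$ in the equilibrium case. In equilibrium,
\begin{equation}\label{transition}
\phi(\xi)=\frac{\pi^2\xi^2}{16}-\frac{\pi^4}{128}+
\begin{cases}
0,&\xi\ge\xi_c,\\[1mm]
\dfrac{\sqrt2\,\pi}{144}(\xi_c-\xi)^3+O\big((\xi_c-\xi)^4\big),&\xi\uparrow\xi_c .
\end{cases}
\end{equation}
\end{corollary}

\noindent{\it Proof.} The limit follows from \eqref{XQ} and the continuity of the rates at $j=0$. The expansion is derived in Appendix \ref{app:exp}. \qed

\medskip
The two initial conditions lead to different tails. As $k\to1$ we have $\lambda\sim4K^2$ and $K'\to\pi/2$, so $\Delta\sim2\sqrt\lambda$ and $\Psi(\xi)\sim\xi^3/12$. In equilibrium the growth is only quadratic, and $\pi^2\xi^2/16$ is the rate for a gap of length $\xi t$ in the equilibrium gas \cite{VV}.

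The optimal paths suggest the following picture, which is not needed for the proofs. They have two empty regions, one ahead of the tracer at time $0$ and one behind it at time $t$. At $\xi_c$ these regions meet, and from then on the tracer can travel through a single hole. A third order transition caused by a merger of frozen regions was found for lattice fermions in \cite{PGA}.

\section{The lower bound}\label{sec:lower}

\subsection{Two basic estimates}

Constants $c,C$ never depend on $t$ or $N$. Let $X,Y$ be strictly ordered periodic configurations and $D=X-Y$. For every nondecreasing function $F$,
\begin{equation}\label{mono}
\sum_{i=1}^NF(D_i)\,[U_i(X)-U_i(Y)]\le0 .
\end{equation}
Indeed, the pair $i<l$ contributes $F(D_l)-F(D_i)$ times $\frac\pi N[\cot\frac{\pi(X_l-X_i)}N-\cot\frac{\pi(Y_l-Y_i)}N]$, and the cotangent decreases on $(0,\pi)$.

The second estimate concerns the equilibrium measure. It is proved in Appendix \ref{app:cbe}.

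\begin{lemma}\label{lem:cbe}
In equilibrium, for every real $N$-periodic Lipschitz function $\psi$ with Fourier coefficients $\hat\psi_n$,
\[
\log\EE\exp\Big(\sum_{i=1}^N\psi(X_i)-\int_0^N\psi\Big)\le\frac1\beta\sum_{n\in\Z}|n||\hat\psi_n|^2+\frac12\int_0^N|\psi'| .
\]
\end{lemma}

For a function $g$ on the line let
\begin{equation}
\En(g)=\frac14\iint\Big(\frac{g(x)-g(x')}{x-x'}\Big)^2\dd x\,\dd x',
\end{equation}
which is the quadratic form of $\frac\pi2|\partial_x|$. If $\psi$ is supported in an interval shorter than $N$, its periodization satisfies
\begin{equation}\label{period}
\sum_n|n||\hat\psi_n|^2=\frac{\En(\psi)}{\pi^2}-\frac1{2\pi^2}\sum_{n\ne0}\iint\frac{\psi(x)\psi(x')}{(x-x'-nN)^2}\,\dd x\,\dd x' .
\end{equation}
The indicator of an interval of length $|x|\le N/2$ lies between two trapezoidal functions with ramps of width $r$, for which $\En\le C\log(2+|x|/r)$. (The lower one is $0$ if $|x|<2r$.) Hence in equilibrium, for $\theta>0$, $1\le r\le N/8$ and any time $\tau$,
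\begin{equation}\label{count}
\EE\,e^{\theta|H(x,\tau)-H(0,\tau)-x|}\le2\exp\big(C\theta^2\log(2+|x|/r)+C\theta r\big).
\end{equation}
By periodicity this holds for all $x$.

\subsection{Proof of Proposition \ref{prop:lower}}

Let $h$ be supported in $\R\times(s_0,s_1)$ with $s_0\le0$ and $s_1>1$, where $s_0=0$ in the lattice case. In this proof we label the particles so that $H(0,s_0t)=0$. Let $a\mapsto a+\chi(a,s)$ be the inverse of $x\mapsto x+h(x,s)$. Define
\[
Y_i(st)=i+t\chi(i/t,s),\qquad -N/2<i\le N/2,
\]
and extend periodically. Let $\tilde\PP$ be the law of the process with the additional deterministic drift $u_i=\dot Y_i-U_i(Y)$ during $[s_0t,s_1t]$.

{\it The cost.} By Girsanov's theorem the relative entropy of $\tilde\PP$ with respect to $\PP$ is $\frac\beta4\int\sum_{i=1}^Nu_i^2\,\dd\tau$. The field $U$ is a gradient and $Y$ begins and ends at the lattice, so the cross term in $u_i^2$ integrates to zero. By the addition formula for the cotangent, the three-body terms in $\sum_iU_i^2$ add up to a constant. Fixing the constant at the lattice, where $U=0$, we get
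\[
\sum_{i=1}^NU_i(Y)^2=\sum_{i=1}^N\sum_{n\ne0}\Big[\frac1{(Y_{i+n}-Y_i)^2}-\frac1{n^2}\Big]
=\sum_{n\ne0}\frac1{n^2}\sum_{i=1}^NW\Big(\frac{Y_{i+n}-Y_i}n\Big),
\]
with $W(v)=v^{-2}+2v-3$. Since $W$ is convex, this is at most $\frac{\pi^2}3\sum_iW(Y_{i+1}-Y_i)$. Passing to Riemann sums, the entropy is at most
\[
\frac{\beta t^2}4\iint\Big[(\partial_s\chi)^2+\frac{\pi^2}3W(1+\partial_a\chi)\Big]\dd a\,\dd s+o(t^2)=\beta t^2\A(h)+o(t^2),
\]
where we changed variables by $\dd a=(1+\partial_xh)\,\dd x$.

{\it The tilted process follows $Y$.} Put $\ell=N/t$ and
\[
\gamma(a)=\Big(1+\frac{\ell^2}{\pi^2}\sin^2\frac{\pi a}\ell\Big)^{1/4},\qquad\gamma_i=\varepsilon t\,\gamma(i/t).
\]
Then $\gamma_i\ge c\varepsilon\sqrt{t(t+|i|)}$ for $|i|\le N/2$. The first two derivatives of $\gamma$ and its H\"older constant of order $1/2$ are bounded uniformly in $\ell$. Write
\[
U_i(Y)=\sum_{n\ge1}\frac{Y_{i+n}+Y_{i-n}-2Y_i}{(Y_{i+n}-Y_i)(Y_i-Y_{i-n})} .
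\]
The denominators are comparable to $n^2$ and the numerators are $O(\min(n^2/t,t))$. When $Y$ is replaced by $Y^+=(Y_i+\gamma_i)$, the denominators change by a factor $1+O(\varepsilon)$ and the numerators change by $O(\varepsilon\min(n^2/t,\sqrt{nt}))$. For small $\varepsilon$ it follows that $|U_i(Y^+)-U_i(Y)|\le C_0\varepsilon$.

Let $D_i(\tau)=X_i(\tau)-Y_i^+(\tau)-C_0\varepsilon(\tau-s_0t)$. By It\^o's formula and \eqref{mono},
\[
e^{-(\tau-s_0t)/(\beta t)}\sum_{i=1}^Ne^{D_i(\tau)/\sqrt t}
\]
is a nonnegative supermartingale under $\tilde\PP$. With probability tending to one, $|X_i(s_0t)-i|\le\gamma_i/2$ for all $i$. This is trivial for the lattice, and in equilibrium it follows from \eqref{count} with $\theta=r=1$ and a union bound. On this event the initial value of the supermartingale is at most $\sum_{i\in\Z}e^{-c\varepsilon\sqrt{t+|i|}}$, which tends to $0$. By the maximal inequality, with probability tending to one all the $D_i$ stay negative on $[s_0t,s_1t]$. The same argument with $Y_i-\gamma_i$ gives the opposite bound.

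Thus $|X_i-Y_i|\le C\varepsilon t$ for $i/t$ in any fixed bounded set, and therefore $|Q(\xi t,t)/t+\xi-\Delta[h]|\le C\varepsilon$. For small $\varepsilon$ the event $\mathsf B=\{Q(\xi t,t)\ge jt\}$ has $\tilde\PP[\mathsf B]\to1$. The entropy inequality
\[
\log\PP[\mathsf B]\ge-\frac{\mathrm{Ent}(\tilde\PP|\PP)+\log2}{\tilde\PP[\mathsf B]}
\]
completes the proof. \qed

\section{The upper bound}\label{sec:upper}

In this section we prove Proposition \ref{prop:upper}. We smooth the height with the Poisson kernel $P_y(x)=y/(\pi(x^2+y^2))$, as is done for the macroscopic problem in \cite{CDG,GZ}. Now $\tilde\PP$ denotes $\PP$ conditioned on $Q(\xi t,t)\ge jt$, and $\tilde\EE$ is its expectation. Both the logarithm of the maximum of its density and its relative entropy equal $\beta t^2(I+o(1))$. We set
\[
h(x,s)=t^{-1}H(xt,st)-x,\qquad x_i(s)=X_i(st)/t,\qquad\ell=N/t .
\]
Under $\tilde\PP$ we have $h(0,0)=0$ and $h(\xi,1)\le-j-\xi$. Time $s$ runs over an interval $[s_0,s_1]\supset[0,1]$ with integer ends, where $s_0=0$ in the lattice case. Let $\mathrm{Ent}_s$ be the relative entropy of the configuration at time $st$.

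\subsection{A priori bounds}

\begin{lemma}\label{lem:apriori}
(a) Uniformly for $s\in[s_0,s_1]$, we have $\tilde\EE|h(x,s)-h(0,s)|^4\le C\log^4(2+|x|)$.

\noindent(b) Suppose that under $\tilde\PP$ the function $h(\cdot,s)$ converges in law to $g$ in $L^1(\dd x/(1+x^2))$. In the equilibrium case, $\En(g)\le I$ almost surely and $\EE\En(g)\le\liminf\mathrm{Ent}_s/(\beta t^2)$. In the lattice case, $\int g^2\le4sI$ almost surely.
\end{lemma}

\noindent{\it Proof.} Consider first the equilibrium case. Taking $\theta=r=t$ in \eqref{count} and using the bound on the density, we get
\[
\tilde\EE\,e^{t^2|h(x,s)-h(0,s)|}\le e^{Ct^2\log(2+|x|)},
\]
which implies (a). For $\psi\in C_c^\infty(\R)$ let $\Lambda_\psi(g)=-\int\psi'g-\En(\psi)/\pi^2$. By duality of quadratic forms $\sup_\psi\Lambda_\psi(g)=\En(g)$, and a countable family of $\psi$ suffices. Lemma \ref{lem:cbe} for the function $\beta t\psi(\cdot/t)$, together with \eqref{period}, gives
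\[
\EE\,e^{\beta t^2\Lambda_\psi(h(\cdot,s))}\le e^{o(t^2)}.
\]
The same bound holds for the maximum of finitely many $\Lambda_\psi$, among which we include $\Lambda_0=0$. Chebyshev's inequality gives the first claim of (b). The entropy inequality, Fatou's lemma and monotone convergence give the second.

In the lattice case let $\chi(a)=t^{-1}(X_{\lfloor at\rfloor}(st)-\lfloor at\rfloor)$. Apply It\^o's formula to $\sum_i(X_i-i)^2$ and use \eqref{mono} with $Y_i=i$. By translation invariance we obtain $\EE\chi(a)^2\le2s/(\beta t)$. If $B$ is shifted by a Cameron--Martin path of norm $v$, then \eqref{mono} shows that $X(st)$ moves by at most $v\sqrt{2st/\beta}$ in $\R^N$. The Gaussian concentration inequality therefore gives, for any interval $J$ of length at most $\ell$,
\begin{equation}\label{conc}
\PP\Big[\|\chi\|_{L^2(J)}\ge\sqrt{2s|J|/(\beta t)}+r\Big]\le e^{-\beta t^2r^2/(4s)} .
\end{equation}
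If $|h(x,s)|\ge r\ge6$, then by the ordering $|\chi|\ge r/3$ on one of the two unit intervals centered at $x\pm r/2$. Hence $\tilde\PP[|h(x,s)|\ge r]\le e^{t^2(C-cr^2)}$, which proves (a).

Up to an error $1/t$, the function $a+\chi(a)$ is the inverse of $x+h(x,s)$. So \eqref{conc} shows that the inverse $a+\bar\chi(a)$ of $x+g(x)$ satisfies $\int\bar\chi^2\le4sI$. Finally $\int g^2=\int\bar\chi^2$, since both are the integral of $2|a-x|$ over the region between the graph and the diagonal. \qed

\subsection{Evolution of the smoothed height}

By F\"ollmer's representation of the entropy \cite{Follmer}, under $\tilde\PP$ the process solves \eqref{sde} on $[s_0t,s_1t]$ with an additional adapted drift $u_i$, and
\begin{equation}\label{follmer}
\frac{\mathrm{Ent}_{s_0}}{\beta t^2}+\frac14\,\tilde\EE\int_{s_0}^{s_1}\|u\|^2\,\dd s=I+o(1),\qquad\|u\|^2=\frac1t\sum_{i=1}^Nu_i^2 .
\end{equation}
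Let $h_y=P_y*h$, the convolution being in $x$, and
\[
\rho=1+\partial_xh_y=\frac1t\sum_{i\in\Z}P_y(x-x_i),\qquad V=-\pi\partial_yh_y,\qquad m=\frac1t\sum_{i\in\Z}u_iP_y(x-x_i).
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{mbound}
m^2\le C_y\,\rho\,\|u\|^2,\qquad\int_{-\ell/2}^{\ell/2}\frac{m^2}\rho\,\dd x\le\|u\|^2 .
\end{equation}

Write $q(\zeta)=\frac\pi\ell\cot\frac{\pi\zeta}\ell$ and $G(\zeta)=t^{-1}\sum_{i=1}^Nq(\zeta-x_i)$, with $\zeta=x+\ii y$. Then $G=V-\ii\pi\rho$, because both sides are holomorphic, have the same imaginary part and tend to $-\ii\pi$ as $y\to\infty$. Also $\partial h_y/\partial x_i=(\pi t)^{-1}\im q(\zeta-x_i)$. The addition formula gives
\[
\frac1{t^2}\sum_{i\ne l}q(\zeta-x_i)\,q(x_i-x_l)=\frac12\Big(G^2+\frac{G'}t\Big)+\text{a real constant}.
\]
It\^o's formula now reads
\begin{equation}\label{evol}
\dd h_y=-(\rho V+m)\,\dd s+\frac1t\Big(\frac1\beta-\frac12\Big)\partial_x\rho\,\dd s+\dd M,\qquad\dd\langle M\rangle\le\frac{C_y}{t^2}\,\rho\,\dd s .
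\end{equation}

Every term of \eqref{evol} is harmonic in $(x,y)$. Hence locally uniform moment bounds at single points give the same bounds for local suprema and for spatial derivatives. By Lemma \ref{lem:apriori}(a), $\rho$ and $V$ have bounded fourth moments. By \eqref{follmer}, \eqref{mbound} and H\"older's inequality, $\rho V+m$ is bounded in $L^{8/5}(\dd s\otimes\tilde\PP)$. The last two terms of \eqref{evol} tend to zero, by Doob's inequality in the case of $M$. Since $h(0,0)=0$, the functions $(x,y,s)\mapsto h_y(x,s)$ are tight for locally uniform convergence on $\{y>0\}$.

It follows from this and Lemma \ref{lem:apriori}(a) that $h(0,s)$ is tight for each $s$. By monotonicity and the same lemma, $h(\cdot,s)$ is then tight in $L^1(\dd x/(1+x^2))$.

We pass to a subsequence along which $h_y$ converges in law on all time intervals, jointly with $h(\cdot,s)$ for rational $s$. From now on $h_y,\rho,V$ denote the limits, and $g_s$ denotes the limit of $h(\cdot,s)$. Then $h_y(\cdot,s)=P_y*g_s$ for rational $s$. In the lattice case $g_0=0$, and we extend $h_y$ by zero to $s<0$. Assertions (a) and (b) of Proposition \ref{prop:upper} follow at once, and it remains to bound the action.

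\subsection{From the entropy to the action}

Let $\psi\in C_c^\infty(\R\times(s_0,s_1))$. Before the limit, \eqref{evol} and \eqref{mbound} give
\[
\iint\big[2h_y\partial_s\psi-2\rho V\psi-\rho\psi^2\big]=\iint\big[2m\psi-\rho\psi^2\big]+o(1)\le\int_{s_0}^{s_1}\|u\|^2\,\dd s+o(1),
\]
with errors that vanish in mean. Take the maximum over finitely many $\psi$, including $0$, pass to the limit by Fatou's lemma, and then exhaust a countable dense family. This shows that in the limit the distribution $m:=-\partial_sh_y-\rho V$ is a function. By \eqref{follmer} and Lemma \ref{lem:apriori}(b),
\begin{equation}\label{cost}
\EE\Big[\En(g_{s_0})+\frac14\int_{s_0}^{s_1}\!\!\int_\R\frac{m^2}\rho\,\dd x\,\dd s\Big]\le I .
\end{equation}

By Lemma \ref{lem:apriori}(b), $\rho-1$ and $V$ are bounded in $L^2(\dd x)\cap L^\infty(\dd x)$, uniformly for $s\in[s_0,s_1]$ and for $y$ bounded below. (For irrational $s$ use continuity and Fatou's lemma.) So $V-\ii\pi(\rho-1)$ belongs to the Hardy spaces $H^2$ and $H^\infty$ above every horizontal line, and its square and cube integrate to zero along such a line. This gives
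\[
\int V^2=\pi^2\int(\rho-1)^2,\qquad\int(\rho-1)V^2=\frac{\pi^2}3\int(\rho-1)^3,
\]
and hence
\begin{equation}\label{cubic}
\int\rho V^2\,\dd x=\frac{\pi^2}3\int(\rho^3-3\rho+2)\,\dd x .
\end{equation}

The flux $w=-\partial_sh_y=\rho V+m$ lies in $L^2(\R\times[s_0,s_1])$ for every $y$. Since $P_y=P_{y/2}*P_{y/2}$, the curve $s\mapsto h_y(\cdot,s)-h_y(\cdot,s_0)$ is absolutely continuous in the Sobolev space $H^1(\R)$. As $V=\pi|\partial_x|h_y$, we obtain $\frac{\dd}{\dd s}\En(h_y)=-\int Vw$. Expanding $m^2=(w-\rho V)^2$ and using \eqref{cubic},
\[
\frac14\int_{s_0}^{s_1}\!\!\int\frac{m^2}\rho=\frac14\int_{s_0}^{s_1}\!\!\int L(\rho,w)+\frac12\big[\En(h_y(\cdot,s_1))-\En(h_y(\cdot,s_0))\big].
\]
Since $\En(h_y(\cdot,s_0))\le\En(g_{s_0})$, the bound \eqref{cost} shows that the expected action over $[s_0,s_1]$ is at most $I$. Letting the interval grow, we get $\EE\A(h_y)\le I$. \qed

\section{The optimal paths}\label{sec:opt}

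In this section we prove Proposition \ref{prop:opt}. The Euler--Lagrange equation of \eqref{action} is the complex Burgers equation $\partial_sf+f\partial_xf=0$ for $f=w/\rho+\ii\pi\rho$ \cite{Matytsin,Guionnet,DKM}. As in \cite{KO}, we solve it by complex characteristics,
\begin{equation}\label{char}
z+sf=x,
\end{equation}
where $f$ and $z$ are functions on a Riemann surface. We then prove optimality directly, by convexity.

\subsection{Two spectral curves}

Let $\NN=\{0,1\}$ in the equilibrium case and $\NN=\{1\}$ in the lattice case. We construct a surface $\Sigma$ with an antiholomorphic involution. Its fixed set consists of circles $\Gamma_n$, $n\in\NN$, which divide $\Sigma$ into an annulus $\Sigma_+$ and its mirror image. The functions $f,z$ are meromorphic, and real on each $\Gamma_n$. With $z_n=z+n(f-\xi)$, they have the following properties.
\begin{itemize}
\item[(P1)] $\im f>0$ on $\Sigma_+$, and $f$ maps each $\Gamma_n$ diffeomorphically onto $\R\cup\{\infty\}$. Its only poles are points $O_n\in\Gamma_n$. Near $O_n$ we have $z_n=(-1)^ncf^{-2}+O(f^{-3})$ with $c>0$.
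\item[(P2)] Apart from $O_1$, the poles of $z$ are a simple pole $O_\infty$ and its mirror image. Near $O_\infty$ we have $f=\ii\pi+O(z^{-2})$.
\item[(P3)] For real $x,s$, with $s>0$ in the lattice case, equation \eqref{char} has $|\NN|+2$ roots in $\Sigma$ if $s\notin\NN$, and $|\NN|+1$ roots if $s\in\NN$, counted with multiplicity.
\end{itemize}

{\it Equilibrium case.} Let $\Sigma$ be the compact curve $\eta^2=R(f)(f^2+\pi^2)$. Its four branch points $\pm\ii\pi$, $d\pm\ii\sigma$ are distinct and not real. Let $\Sigma_+=\{\im f>0\}$, and let $\Gamma_0,\Gamma_1$ be the circles over the real line on which $\eta>0$ and $\eta<0$, respectively. Set
\begin{equation}
Y=\frac{(f-b)\,\eta}{f^2+\pi^2},\qquad z=\frac{Y-f+\xi}2 .
\end{equation}
With $\Pi(f)=(f-\xi)^2(f^2+\pi^2)$ and $\kappa=-\Pi'(b)=2d(\pi^2+b^2-bd)>0$, comparison of coefficients gives
\begin{equation}\label{tangent}
Y^2(f^2+\pi^2)=(f-b)^2R(f)=\Pi(f)-\Pi(b)+\kappa(f-b).
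\end{equation}
Hence $(-1)^nY=f-\xi+\kappa/(2f^2)+O(f^{-3})$ at $O_n$, which is (P1) with $c=\kappa/4$. Property (P2) holds at the branch point over $\ii\pi$. Property (P3) follows by counting the poles of $z+sf$.

{\it Lattice case.} Let $Z$ be Jacobi's zeta function of modulus $k$ \cite[Chapter 22]{WW}. It is odd, $2K$-periodic and real on the real axis. It has simple poles of residue $1$ at the points congruent to $\ii K'$, and
\[
Z'=\mathrm{dn}^2-E/K,\qquad Z(u+2\ii K')=Z(u)-\ii\pi/K,\qquad\im Z=-\frac\pi{2K}\ \text{ on }\ \R+\ii K'.
\]
Let $u_*\in(0,K)$ be the zero of $Z'$ and put $\varsigma=-\frac12Z''(u_*)=k^2\,\mathrm{sn}\,u_*\,\mathrm{cn}\,u_*\,\mathrm{dn}\,u_*>0$. From $\mathrm{dn}^2u_*=E/K$ we get $4K^3\varsigma=\lambda(k)$.

Let $\Sigma$ be the cylinder $\{|\im u|<K'\}/2K\Z$, with upper half $\Sigma_+$ and real circle $\Gamma_1$. Define
\begin{equation}
f=\ii\pi-2K\big[Z(u+u_*-\ii K')-Z(u_*)\big],\qquad z_1=-2K\big[Z(u)+Z(u_*)\big],
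\end{equation}
and $z=z_1-f+\xi$. Here $O_1=-u_*$, while $O_\infty=\ii K'$ lies on the boundary circle $\Gamma_\infty=\{\im u=K'\}$. On $\Gamma_\infty$ we have $\im f=\im z_1=\pi$, so $z$ is real there. The local expansions are
\begin{equation}\label{local}
\begin{aligned}
f&\sim-2K/\delta,& z_1&\sim-2K\varsigma\delta^2&&\text{at }u=-u_*+\delta,\\
f-\ii\pi&\sim2K\varsigma\delta^2,& z_1&\sim-2K/\delta&&\text{at }u=\ii K'+\delta .
\end{aligned}
\end{equation}
By the maximum principle, $\im f>0$ and $\im z<0$ on $\Sigma_+$. Therefore $f$ on $\Gamma_1$ and $z$ on $\Gamma_\infty$ have no critical points. Each has one simple pole, so each is a diffeomorphism onto $\R\cup\{\infty\}$. This gives (P1) and (P2).

For $s>0$ we have $\im(z+sf)=\pm\pi s$ on the boundary of $\Sigma$, so the number of roots of \eqref{char} does not depend on $x\in\R$. For large $x$ there is one root near each pole of $z+sf$. The root near $O_\infty$ lies in $\Sigma_+$, because it has $\im z=-s\im f<0$. This proves (P3).

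\subsection{The solution of the Burgers equation}

For $s\notin\NN$ the function $z+sf$ has exactly one pole, a simple one, on each $\Gamma_n$. So each $\Gamma_n$ carries an odd number of roots of \eqref{char}. By (P3) there are two possibilities. Either there is exactly one root in $\Sigma_+$, and we select it; or one circle carries three roots, and we select the one with the middle value of $f$. A multiple root is always a middle root, so the selected root $\zeta(x,s)$ is continuous. We write $f(x,s)=f(\zeta(x,s))$.

{\it The lines $s=n$.} For $s=n$, property (P3) and the same parity argument show that $z_n$ takes each value at most twice on $\Gamma_n$. It has a double zero at $O_n$. Hence $(-1)^nz_n$, as a function of $f\in\R$, is positive and has a single critical point, a maximum of height $a$. For $0<(-1)^n(x-n\xi)<a$ the equation $z_n=x-n\xi$ has two solutions $f_-<f_+$ on $\Gamma_n$. Let $\nu_n=f_+-f_-$ on this interval and $\nu_n=0$ elsewhere. Then
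\begin{equation}\label{mass}
\int\nu_n\,\dd x=\int_{\Gamma_n}|z_n|\,\dd f .
\end{equation}
As $s\to n$ with $x\ne n\xi$, one root escapes to $O_n$ with $f\sim(x-n\xi)/(s-n)$, and the others converge to the roots at $s=n$. Outside the support of $\nu_n$ the selected root is therefore continuous across the line. On the support, as $s$ increases, it jumps from $f_-$ to $f_+$ if $n=0$, and from $f_+$ to $f_-$ if $n=1$.

{\it The points $(n\xi,n)$.} Suppose that $(x,s)$ lies in a bounded set and $|f(x,s)|$ is large. Then $\zeta$ is close to some $O_n$. In the coordinate $v=1/f$, equation \eqref{char} reads
\[
\vartheta(v)-(x-n\xi)v+(s-n)=0,\qquad\vartheta(v)=vz_n=O(v^3).
\]
There is a second root $v'$ with $|v'|\le|v|$, namely the conjugate root or one of the two outer real roots. Taking the divided difference between $v$ and $v'$ gives $x-n\xi=O(|v|^2)$, and then $s-n=O(|v|^3)$. So $f(x,s)$ is locally bounded away from the points $(n\xi,n)$, and near them
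\begin{equation}\label{sing}
|f(x,s)|\le C\big(|x-n\xi|^{1/2}+|s-n|^{1/3}\big)^{-1}.
\end{equation}
In particular $f\in L^3_{\rm loc}$, and $f(\cdot,s)$ has one-sided limits in $L^1_{\rm loc}$ as $s\to n$.

{\it Infinity and the initial line.} For large $r=|(x,s)|$, property (P2) and Rouch\'e's theorem give a root near $O_\infty$ with $z=x-\ii\pi s+O(1)$. It lies in $\Sigma_+$, so
\begin{equation}\label{decay}
f(x,s)=\ii\pi+O(r^{-2}).
\end{equation}
In the lattice case the equation $z=x$ has a simple root on $\Gamma_\infty$, which moves into $\Sigma_+$ for small $s>0$. Thus $f(x,s)$ is continuous up to $s=0$, with $\im f(x,0+)=\pi$. In that case we put $f=\ii\pi$ for $s<0$.

{\it The potential.} Let
\[
T(\zeta;x,s)=xf-\frac{sf^2}2-\int^\zeta z\,\dd f,\qquad S(x,s)=T(\zeta(x,s);x,s),
\]
defined locally for $s\notin\NN$. Let $(x',s')$ be at a small distance $\delta$ from $(x,s)$, with selected roots $\zeta'$ and $\zeta$. The function $x-sf-z$ vanishes at $\zeta$ and is $O(\delta)$ at $\zeta'$. It is a power of a local coordinate, so it is $O(\delta)$ on the segment between them. Hence $T(\zeta';x,s)-T(\zeta;x,s)=o(\delta)$. It follows that $S$ is $C^1$, even at multiple roots, and
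\[
\dd S=f\,\dd x-\tfrac12f^2\,\dd s .
\]
Adding the jumps and using \eqref{sing}, we obtain, in the sense of distributions on $\R^2$,
\begin{equation}\label{weak}
\partial_sf+\tfrac12\partial_xf^2=\nu_0(x)\,\delta_0(s)-\nu_1(x)\,\delta_1(s).
\end{equation}
In the lattice case $\nu_0$ is to be replaced here by the bounded function $\re f(x,0+)$.

The differential $z\,\dd f$ is regular at $O_\infty$ by (P2). Its period around $\Sigma_+$ equals $\int_{\Gamma_1}z_1\,\dd f$, which is real. So $\im S$ is single valued, and we define $h^*$ by
\[
x+h^*(x,s)=\frac1\pi\im S(x,s)+\text{const}.
\]
Since $\im\int^\zeta z\,\dd f$ is constant on $\Gamma_n\setminus\{O_n\}$, the function $h^*$ is continuous across the lines $s=n$, and $x+h^*(x,n)$ is constant on the support of $\nu_n$. Up to a constant,
\[
S=(x-n\xi)f-\tfrac12(s-n)f^2-\int^\zeta z_n\,\dd f .
\]
As $(x,s)\to(n\xi,n)$ we have $\zeta\to O_n$, so \eqref{sing} shows that $h^*$ is continuous at these points too. Its gradient is given by
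\begin{equation}\label{grad}
1+\partial_xh^*=\frac{\im f}\pi,\qquad-\partial_sh^*=\frac{\im f}\pi\,\re f .
\end{equation}
By \eqref{decay} we may choose the constant so that $h^*\to0$ at infinity. In the lattice case this gives $h^*(x,0)=0$, and we extend $h^*$ by zero. Thus $h^*$ is a path satisfying (a). Its action is finite, because the integrand is $O(1+|f|^3)$ locally and $O(r^{-4})$ at infinity.

\subsection{Optimality}

Let $h$ be a path of finite action. Truncating $h$ at high levels $\pm C$ does not increase the action and does not change the right hand side of \eqref{calib}. So we may assume that $\psi=h-h^*$ is bounded. Finite action and H\"older's inequality give $\partial_x\psi\in L^3_{\rm loc}$ and $\partial_s\psi\in L^{3/2}_{\rm loc}$.

Writing $L[h]$ for the integrand in \eqref{action}, we have almost everywhere
\begin{equation}\label{subgrad}
L[h]-L[h^*]\ge-2\re f\;\partial_s\psi-(\re f^2+\pi^2)\,\partial_x\psi .
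\end{equation}
Where $\im f>0$, this is the tangent plane inequality for $L$ at the point \eqref{grad}. Where $f$ is real, it follows from $w^2/\rho\ge2fw-f^2\rho$.

Multiply \eqref{subgrad} by a smooth cutoff $\theta_r$ at radius $r$, integrate, and apply the real part of \eqref{weak} to the test function $\theta_r\psi$. This is justified by mollification, since $\psi$ is continuous and $f\in L^3_{\rm loc}$. By \eqref{decay} the terms containing $\nabla\theta_r$ are $O(1/r)$. Letting $r\to\infty$ gives \eqref{calib}. In the lattice case the term at $s=0$ vanishes, because $\psi(\cdot,0)=0$.

It remains to compute the masses \eqref{mass}. In equilibrium, $z_0$ on $\Gamma_0$ and $-z_1$ on $\Gamma_1$ are the same function of $f$, and its integral is $2\lambda(b,d)$ by \eqref{ldef}. In the lattice case, integrate $z_1^2\,\dd f$ around a period rectangle whose lower side lies just below the real axis. The shift $u\to u+2\ii K'$ adds $2\pi\ii$ to $z_1$ and preserves $\dd f$. By \eqref{local} the only pole is at $\ii K'$, with residue $16K^3\varsigma$. Hence $-4\pi\ii\int_{\Gamma_1}z_1\,\dd f=2\pi\ii\cdot16K^3\varsigma$, that is,
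\begin{equation}\label{Aperiod}
\int_{\Gamma_1}z_1\,\dd f=-2\lambda(k).
\end{equation}
This proves (b).

As $x+h(x,n)$ is nondecreasing, (b) implies
\begin{equation}\label{support}
\A(h)\ge\A(h^*)+\lambda\,(\Delta[h]-\Delta[h^*]).
\end{equation}
We take $h=0$, and then let $h$ be another member of the family with the same $\xi$. This gives
\begin{equation}\label{dA}
0\le\A(h^*)\le\lambda\,\Delta[h^*],\qquad\dd\A(h^*)=\lambda\,\dd\Delta[h^*].
\end{equation}

\subsection{Evaluation of the action}

{\it Equilibrium case.} By the definition of $h^*$,
\[
\Delta[h^*]=\xi+\frac1\pi\im\int_{\Gamma_0}^{\Gamma_1}z\,\dd f=\xi+\frac1\pi\im\int_d^{d+\ii\sigma}Y\,\dd f=\xi+j(b,d).
\]
Here the contour goes from $\Gamma_0$ up to the branch point $d+\ii\sigma$ and returns on the other sheet.

At fixed $\xi$, the derivative of $\kappa$ with respect to $d$ is $\Pi''(b)=2R(b)>0$. Let a dot denote the derivative in $\kappa$. From \eqref{tangent}, $\dot Y=1/(2\eta)$ at fixed $f$, so
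\begin{equation}\label{derivs}
\dot\lambda=\frac18\int_\R\frac{\dd f}{|\eta|}>0,\qquad
\dot\jmath=\frac1{2\pi}\int_0^1\re\frac1{\sqrt{(d+\ii\sigma v)^2+\pi^2}}\,\frac{\dd v}{\sqrt{1-v^2}}>0 .
\end{equation}
The admissible values of $d$ form the interval $(0,\infty)$ if $\xi<\xi_c$. Otherwise they form $(0,d_-)\cup(d_+,\infty)$, where $d_\pm$ are the zeros of $\sigma$. From \eqref{jdef} and \eqref{ldef} we read off three limits:
\begin{itemize}
\item as $d\to0$, $j\to-\xi$ and $\lambda\to0$;
\item as $d\to d_\pm$, $j\to0$ and $\lambda$ stays bounded;
\item as $d\to\infty$, $j\sim\frac{\sqrt3}2d^2$.
\end{itemize}
So $d\mapsto j$ is one to one, with the range stated in Theorem \ref{thm:eq}.

We now apply Riemann's bilinear relation to $Y\,\dd f$ and the holomorphic differential $\omega=\dd f/(2\eta)$. As cycles we take the core of $\Sigma_+$ and the lift of the segment $[d-\ii\sigma,d+\ii\sigma]$, which intersect once. The periods of $Y\,\dd f$ are $4\lambda$ and $4\pi\ii j$. Those of $\omega$ are $4\dot\lambda$ and $4\pi\ii\dot\jmath$. The differential $Y\,\dd f$ has poles only at $O_0$ and $O_1$, with no residues. At $O_0$,
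\[
\int\omega=\text{const}-\frac1{2f}-\frac d{4f^2}+O(f^{-3}),\qquad Y=f-\xi+O(f^{-2}).
\]
So the residue of $(\int\omega)\,Y\,\dd f$ is $-(\xi+b)/4$, and it is the same at $O_1$. The bilinear relation gives
\begin{equation}\label{legendre}
\lambda\dot\jmath-j\dot\lambda=\frac{\xi+b}{16}
\end{equation}
up to a sign, which is constant on the connected set of admissible pairs. To fix it let $d\to0$ with $\xi\ne0$. Then $\dot\lambda\to1/8$, $\lambda=O(d)$ and $\dot\jmath=O(d^{-1/2})$, so the left hand side tends to $\xi/8$, as in \eqref{legendre}.

By \eqref{legendre}, the function
\[
\frac{\lambda j}2+\frac{(\xi+b)\kappa+\Pi(b)}{32}
\]
has derivative $\lambda\dot\jmath$, which by \eqref{dA} is also the derivative of $\A(h^*)$. Expanding the polynomial shows that this function is the right hand side of \eqref{Phi}. Both it and $\A(h^*)$ vanish as $d\to0$. At $d_-$ and $d_+$ it has the common limit $\pi^2\xi^2/16-\pi^4/128$, and by \eqref{support} the action also has equal limits at these two points. So the two agree for all admissible $d$, and $\Phi(\xi,\cdot)$ is continuous.

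{\it Lattice case.} The functions $K$, $K-E$ and $E-k'^2K$ increase with $k$. So does $KE$, since its derivative is $(E^2-k'^2K^2)/(kk'^2)$ and $E>k'K$. Hence $\lambda(k)$ increases from $0$ to $\infty$.

From $h^*(\cdot,0)=0$ and $z=z_1-f+\xi$ we get
\[
\Delta[h^*]=\frac1\pi\im\int_{O_\infty}^{O_1}z_1\,\dd f .
\]
Consider the differential $\Omega=\partial_kz_1\,\dd f-\partial_kf\,\dd z_1$. It is unchanged under $k$-dependent changes of the coordinate $u$, so it is well defined on the cylinder. Using the coordinates $u+u_*$ and $u-\ii K'$, we see that it is real along $\Gamma_1$ and $\Gamma_\infty$. By \eqref{local} it is regular at $O_1$ and $O_\infty$, and in these coordinates $z_1\partial_kf$ vanishes at the two points. By the maximum principle $\Omega=c_k\,\dd u$ with $c_k$ real.

Now $\partial_k(z_1\,\dd f)=\Omega+\dd(z_1\partial_kf)$. Differentiating \eqref{Aperiod} gives $2Kc_k=-2\partial_k\lambda$, and therefore
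\[
\partial_k\Delta[h^*]=-\frac{K'c_k}\pi=\frac{K'}{\pi K}\,\partial_k\lambda .
\]
As $k\to0$, by \eqref{dA}, $\Delta[h^*]$ decreases to a limit $\Delta_0\ge0$ and $\A(h^*)\to0$. Suppose that $\Delta_0>0$, and choose an optimal equilibrium path $h^\circ$ with $0<\Delta[h^\circ]<\Delta_0$. A lattice path is also a path for the equilibrium problem, so \eqref{support} gives $\A(h^*)\ge\A(h^\circ)>0$ for all $k$. This is a contradiction.

Thus $\Delta[h^*]=\Delta(k)$, and $\A(h^*)=\Psi(\Delta(k))$ by \eqref{dA}. Finally $\Delta(k)\sim2\sqrt{\lambda(k)}\to\infty$ as $k\to1$. This completes the proof of Proposition \ref{prop:opt}. \qed

\appendix
\section{Exponential moments for the circular ensemble}\label{app:cbe}

We prove Lemma \ref{lem:cbe}, in the angular variable $\theta=2\pi x/N$. The martingale below and its Gaussian limit are those studied by Chhaibi and Najnudel \cite{CN}. By Fej\'er approximation we may assume that $\psi$ is a trigonometric polynomial. Let $\Lambda_N=\sum_l\psi(\theta_l)-N\hat\psi_0$. We use two known results.

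First, $\Lambda_N$ converges in law, as $N\to\infty$, to a centered Gaussian variable of variance $\frac2\beta\sum_n|n||\hat\psi_n|^2$ \cite{JM}.

Second, let $\alpha_n$, $n\ge0$, be independent and rotation invariant in the unit disc, with $|\alpha_n|^2$ of law $\mathrm{Beta}(1,\beta(n+1)/2)$. Define polynomials by $p_0=p_0^*=1$ and
\[
p_{n+1}=zp_n-\bar\alpha_np_n^*,\qquad p_{n+1}^*=p_n^*-\alpha_nzp_n .
\]
If $\upsilon$ is independent and uniform on the unit circle, then
\[
p_{N-1}^*-\upsilon zp_{N-1}=\prod_{l=1}^N(1-ze^{-\ii\theta_l}),
\]
where the $\theta_l$ form the circular $\beta$-ensemble \cite[Theorem 1 and Proposition B.2]{KN}.

The function $q_n=zp_n/p_n^*$ is a Blaschke product, and the recursion gives $|q_{n+1}|\le|z|(|q_n|+|\alpha_n|)$. Hence $\EE|q_n(z)|^2=O(1/n)$ for $|z|\le1/2$. For these $z$,
\[
\log p_n^*=\sum_{m<n}\log(1-\alpha_mq_m)
\]
is a martingale bounded in $L^2$, and so is each of its Taylor coefficients. It follows that
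\[
M_n=\frac1\pi\int_0^{2\pi}\psi'(\theta)\,\im\log p_n^*(e^{\ii\theta})\,\dd\theta
\]
is a martingale which converges in $L^2$ to a limit $M_\infty$. An integration by parts gives
\[
\Lambda_N=M_{N-1}+\frac1\pi\int_0^{2\pi}\psi'(\theta)\,\im\log\big(1-\upsilon q_{N-1}(e^{\ii\theta})\big)\,\dd\theta .
\]
The last term is at most $\frac12\int|\psi'|$ in absolute value. It also tends to zero in probability, since it involves only finitely many Taylor coefficients. So $M_\infty$ has the Gaussian law above. By Jensen's inequality,
\[
\EE\,e^{M_{N-1}}\le\EE\,e^{M_\infty}=\exp\Big(\frac1\beta\sum_n|n||\hat\psi_n|^2\Big),
\]
which proves the lemma. \qed

\section{Expansion near the critical velocity}\label{app:exp}

We prove the second line of \eqref{transition}. Let $e=b-d$ and $F(f)=(f^2+\pi^2)^{-1/2}$. The condition $j(b,d)=0$ and the definition of $\sigma$ read
\[
\int_{-1}^1(\ii\sigma v-e)\,F(d+\ii\sigma v)\sqrt{1-v^2}\,\dd v=0,\qquad\sigma^2=\pi^2-2d^2-2de .
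\]
By the implicit function theorem they determine $d$ and $e$ as analytic functions of $\sigma^2$ near $\sigma=0$, $d=\pi/\sqrt2$, $e=0$. Taylor expansion of the first equation gives
\[
e\Big(F(d)-\frac{\sigma^2}8F''(d)\Big)=-\frac{\sigma^2}4F'(d)+\frac{\sigma^4}{48}F'''(d)+O(\sigma^6).
\]
At $d=\pi/\sqrt2$ we have $F''=0$ and $d\,F'''/F=8/(9\pi^2)$. Hence
\[
de=\frac{\sigma^2d^2}{4(d^2+\pi^2)}+\frac{\sigma^4}{54\pi^2}+O(\sigma^6).
\]
Solving this together with the second equation, we find
\[
d^2=\frac{\pi^2}2-\frac{7\sigma^2}{12}+O(\sigma^4),\qquad
de=\frac{\sigma^2}{12}-\frac{5\sigma^4}{108\pi^2}+O(\sigma^6),\qquad
e^2=\frac{\sigma^4}{72\pi^2}+O(\sigma^6).
\]
The last term of \eqref{Phi} is therefore
\[
\frac{\sigma^2}{128}\big(\sigma^2-12de-8e^2\big)=\frac{\sigma^6}{288\pi^2}+O(\sigma^8).
\]
Finally $\xi^2=2\pi^2-2\sigma^2+e^2$. So small $\sigma>0$ corresponds to $\xi$ slightly below $\xi_c$, with $\sigma^2=\xi_c(\xi_c-\xi)+O((\xi_c-\xi)^2)$. By the uniqueness in Theorem \ref{thm:eq}, this pair $(b,d)$ is the one which gives $\phi(\xi)$. Since $\xi_c^3/(288\pi^2)=\sqrt2\,\pi/144$, we obtain \eqref{transition}. \qed

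\end{document}
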